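\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lthe}{Theorem}
\newtheorem{lpro}{Proposition}
\newtheorem{llem}{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\I}{\mathbb I}
\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M^1}
\newcommand{\kgp}{\mathbb K^{\mathrm{GP}}}
\newcommand{\oo}{\mathfrak o}
\newcommand{\eps}{\varepsilon}
\newcommand{\ac}{\alpha_c}
\newcommand{\mean}[1]{\langle #1\rangle}

\title{Self-similar random metric spaces glued along arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study distributional fixed-point equations in which independent rescaled copies of a random measured metric space are glued at random points along an arbitrary finite connected graph. When the graph has cycles, distances are minima over competing routes, and they obey no linear or finite-dimensional recursion. We prove that there is nevertheless a single critical scaling exponent $\ac$. At this exponent the equation has a non-trivial solution with finite mean, unique up to scale, whose multiples attract all laws with finite mean. It is a compact geodesic space of Hausdorff and Minkowski dimension $1/\ac$. If length is added at each step, a solution exists exactly when the exponent exceeds $\ac$. The method also gives almost sure scaling limits for the supercritical series-parallel graph of Hambly and Jordan, for the dual of the random Apollonian network, and for graphs grown by vertex splitting.
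\end{abstract}

\section{Introduction}

Cutting the Brownian continuum random tree at the branchpoint of three random leaves produces three independent rescaled copies of it \cite{Ald}. Albenque and Goldschmidt \cite{AG} proved that this property characterizes the tree. Their theorem raises general questions. Let $\Phi$ be a recipe that glues independent rescaled copies of a random measured metric space, seen as a map on distributions. Does the equation
\begin{equation}\label{fix}
\aleph=\Phi(\aleph)
\end{equation}
have a solution? Is it unique, can it be reached by iterating $\Phi$, and what is its dimension? Answers were given by Broutin and Sulzbach \cite{BS}, by Rembart and Winkel \cite{RW}, by Chee, Rembart and Winkel \cite{CRW}, and by Iziquel \cite{Izi}, whose paper is our starting point.

In all these works the copies are arranged along a tree. The blocks inserted between the copies in \cite{Izi} may contain loops, but the list of copies crossed by a geodesic is still known in advance. The height of a random point therefore solves a linear equation, which gives the scaling exponent and underlies the proofs.

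This fails in the simplest example with a cycle. Take two copies of the space, sample two points in each, and identify them in pairs. The distance between points of different copies is now a minimum of two sums. It involves three points in each copy, whose distances involve up to five points at the next scale, and so on. No finite family of distances satisfies a closed equation, and there is no apparent formula for the exponent.

This article removes the tree assumption. We answer the four questions for every gluing at random points along a finite connected graph, which may itself be random. We assume no symmetry, no density for the scaling factors, and no contraction condition. For finitely many pieces, the equations of \cite{BS}, without added length, and those of \cite{Izi}, with added length, become the cases $\alpha=\ac$ and $\alpha>\ac$ of one theory. Iziquel points out in \cite[Section 3.3]{Izi} that a common treatment was missing.

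The method also applies to discrete models for which no exact solution is known. In the series-parallel graph of Hambly and Jordan \cite{HJ}, the distance $D_n$ between the poles was recently shown to have an almost sure exponential growth rate $\lambda$ \cite{DHLZ}. We prove that, throughout the supercritical phase, $D_n/\lambda^n$ converges almost surely to a positive limit, and that the whole graph has a scaling limit. We also obtain scaling limits for the dual of the random Apollonian network and for a family of vertex-splitting graphs.

Section \ref{s:prelim} fixes notation. Section \ref{s:setting} describes the model and compares it with earlier ones. Section \ref{s:results} states the results and sets up the coupling used in the proofs. Existence, uniqueness and convergence are proved in Section \ref{s:proofs}, the geometric statements in Section \ref{s:geo}, and the applications in Section \ref{s:app}.

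\section{Preliminaries}\label{s:prelim}

\subsection{Spaces and distance arrays}

Write $\N=\{1,2,\dots\}$ and $[K]=\{1,\dots,K\}$, and fix an integer $k\ge0$. A \emph{space} is a complete separable metric space with a probability measure $\mu$ and $k$ distinguished points $\rho_1,\dots,\rho_k$, called \emph{marks}. We discard everything outside the support of $\mu$ and the marks. When $k=1$, the mark is the \emph{root}. Let $\kgp$ be the set of isometry classes of spaces, with the Gromov--Prokhorov topology. The space $c\X$ is $\X$ with distances multiplied by $c$. We abbreviate Gromov--Hausdorff--Prokhorov to GHP.

Let $P=\{\rho_1,\dots,\rho_k\}\sqcup\N$ and $P_N=\{\rho_1,\dots,\rho_k\}\sqcup[N]$. The elements of $\N\subset P$ are called \emph{samples}. An \emph{array} is a pseudometric $D$ on $P$, and $|D|:=\sup_{a,b}D(a,b)$. Arrays are ordered entrywise and carry the product topology. We write $\I$ for the array equal to $1$ off the diagonal. A random array is \emph{exchangeable} if its law is invariant under finite permutations of the samples. In that case we set
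\[
\mean D:=\max_{a,b\in P}\E[D(a,b)]=\max_{a,b\in P_2}\E[D(a,b)].
\]

The \emph{distance array} of a random space records the distances between its marks and a sequence of independent $\mu$-distributed points. Its law determines the law of the space. Moreover, random spaces converge in distribution in $\kgp$ to a given random space if and only if their distance arrays do; see \cite{GPW} and \cite[Theorem 5]{DGP}. We let $\M$ be the set of laws on $\kgp$ whose distance array satisfies $\mean D<\infty$. A law is \emph{trivial} if $\mu$ is almost surely a Dirac mass.

\subsection{Two classical tools}

Let $F$ be a square-integrable function of independent variables, and let $F^{(u)}$ be its value after resampling the variable of index $u$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} states that
\begin{equation}\label{ES}
\operatorname{Var}F\le\sum_u\E\big[(F^{(u)}-F)_+^2\big].
\end{equation}

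We write $\dim_{\rm H}$ and $\dim_{\rm M}$ for the Hausdorff and Minkowski dimensions. The mass distribution principle \cite[Chapter 4]{Fal} states that a separable metric space has $\dim_{\rm H}\ge s$ if it carries a non-zero finite measure $\bar\mu$ such that
\begin{equation}\label{mdp}
\liminf_{r\to0}\frac{\log\bar\mu(B(z,r))}{\log r}\ge s\qquad\text{for $\bar\mu$-almost every }z.
\end{equation}

\section{Setting}\label{s:setting}

\subsection{Gluing along a graph}

A \emph{rule} $\G$ consists of the following data.
\begin{itemize}
\item A number $K\ge1$ of \emph{pieces}, scaling factors $R_1,\dots,R_K\in(0,1)$, and masses $S_1,\dots,S_K>0$ with sum $1$.
\item Integers $\nu_1,\dots,\nu_K\ge0$. The \emph{ports} of piece $i$ are the pairs $(i,a)$ with $a\in P_{\nu_i}$. Thus a piece has $k$ marked ports and $\nu_i$ sampled ports.
\item A graph $\Gamma$ on the set of ports, whose edges are called \emph{links}. It must become connected when the ports of each piece are merged.
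\item A length $L_e\ge0$ for each link $e$.
\item Indices $i_1,\dots,i_k\in[K]$.
\end{itemize}

Fix $\alpha>0$. Given $K$ spaces, multiply the distances of the $i$th by $R_i^\alpha$ and its measure by $S_i$. Place its marked ports at its marks, and its sampled ports at independent points drawn from its normalized measure. Join the two ends of each link $e$ by an edge of length $L_e$. Take the shortest-path pseudometric, and identify points at distance zero. The $a$th mark of the resulting space is the $a$th mark of piece $i_a$.

From now on the rule is random. For a law $\aleph$ on $\kgp$, let $\Phi(\aleph)$ be the law of the output when the inputs are independent with law $\aleph$, and independent of $\G$. This defines Equation \eqref{fix}. We write $L=0$ if all links almost surely have length zero.

\subsection{Hypotheses}

Set $|\G|:=K+\sum_i\nu_i$. Throughout the paper we assume that
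\begin{equation}\tag{H1}\label{H1}
\E\Big[\sum_iR_i\Big]=1,\qquad \E\Big[\sum_eL_e\Big]<\infty,\qquad \E\big[|\G|^j\big]<\infty\ \text{ for all }j.
\end{equation}
In particular $\Pb(K\ge2)>0$.

\paragraph{Marks.} The general theorems concern unrooted and rooted spaces:
\begin{equation}\tag{H2}\label{H2}
\begin{gathered}
\text{either $k=0$, or $k=1$ and with positive probability the roots}\\
\text{of the pieces do not all lie in one component of $\Gamma$.}
\end{gathered}
\end{equation}
The excluded rooted case is degenerate. There, for $L=0$, each iteration multiplies the height of a random point by a factor smaller than $1$, so the only solution is a single point. With more marks, uniqueness can fail: the Sierpi\'nski gaskets drawn in all Euclidean triangles, with their intrinsic metrics, solve the same equation with $k=3$. We treat two models with several marks in Section \ref{s:app}.

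\paragraph{Added length.} For equations with added length, we assume that
\begin{equation}\tag{H3}\label{H3}
\begin{gathered}
\text{with positive probability, the links of length zero}\\
\text{do not suffice to connect the pieces.}
\end{gathered}
\end{equation}

\subsection{Related models}

The equations of \cite{BS} are obtained with $k=1$ and $L=0$, by linking the root of each piece to the single sampled port of its parent in a structural tree. Those of \cite{Izi} with a finite structural tree are obtained by replacing each block with the complete graph on its attachment points. Hypothesis \eqref{H3} is then the added-length hypothesis of \cite{Izi}. We do not treat gluings with infinitely many pieces, which are allowed in \cite{RW,CRW,Izi}.

The closest work with cycles is that of Khristoforov, Kleptsyn and Triestino \cite{KKT}, continued in \cite{KT}. It answers a question of Benjamini on multiplicative cascades over hierarchical graphs. The copies are glued at two marks, so the problem reduces to a scalar $(\min,+)$ equation. These authors prove existence, and they prove uniqueness and attractiveness when the cascade factor has a suitably regular positive density on $(0,\infty)$. They also prove existence on the Sierpi\'nski gasket. Their results cover strongly disordered, non-compact regimes, which ours do not. They do not cover gluing at sampled points, or models without a smoothing random factor such as those of Section \ref{ss:app}.

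For a broad class of self-similar quotients of the line, B\"aumler and Hutchcroft \cite{BH} prove that a distance exponent exists, without constructing a limiting metric.

\section{Main results}\label{s:results}

\subsection{Existence, uniqueness and attractiveness}

The critical exponent $\ac$ is defined in \eqref{defac} below. It does not depend on the lengths $L_e$.

\begin{lthe}\label{t:main}
Assume \eqref{H2} and $L=0$. Then $\ac\in(0,1)$, and the following hold.
\begin{enumerate}
\item[(i)] If $\alpha=\ac$, there is a random space $\X$, with non-trivial law, such that the solutions of \eqref{fix} in $\M$ are exactly the laws of $c\X$ for constants $c\ge0$.
\item[(ii)] If $\alpha>\ac$, the only solution in $\M$ is the one-point space.
\item[(iii)] If $\alpha<\ac$, every solution is trivial.
\end{enumerate}
\end{lthe}

\begin{lthe}\label{t:conv}
Assume \eqref{H2}, $L=0$ and $\alpha=\ac$. For every $\aleph\in\M$ there is a constant $c\ge0$ such that $\Phi^n(\aleph)$ converges weakly to the law of $c\X$. If the measure has no atom $\aleph$-almost surely, then $c>0$. If $\aleph$ is carried by compact spaces and the diameter has all moments, then the convergence also holds in the GHP topology.
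\end{lthe}

Note that the iterates are not renormalized. Although $\ac$ is defined only through an exponential growth rate, no correction term appears.

\begin{lthe}\label{t:length}
Assume \eqref{H2} and \eqref{H3}. Then \eqref{fix} has a solution if and only if $\alpha>\ac$. In that case it has exactly one solution in $\M$, and $\Phi^n(\aleph)$ converges weakly to it for every $\aleph\in\M$.
\end{lthe}

For structural trees, Theorem \ref{t:main} identifies $\ac$ with the exponent of \cite{BS}. The contraction hypothesis of \cite{Izi} then reads $\alpha>\ac$.

\subsection{Fractal dimensions of the fixed point}

\begin{lthe}\label{t:geo}
The space $\X$ of Theorem \ref{t:main} is almost surely compact and geodesic, and its measure has full support and no atom. Its diameter has all moments. Almost surely,
\[
\dim_{\rm H}\X=\dim_{\rm M}\X=1/\ac .
\]
\end{lthe}

\subsection{Application to discrete models}\label{ss:app}

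\subsubsection{The series-parallel graph}

Start from one edge, whose ends are the \emph{poles}. At each step, replace every edge independently by two edges in series with probability $\mathbf p$, and by two edges in parallel otherwise. Let $G_n$ be the graph after $n$ steps and $D_n$ the distance between its poles.

Hambly and Jordan \cite{HJ} showed that $D_n$ grows exponentially when $\mathbf p>1/2$. Chen, Derrida, Duquesne and Shi \cite{CDDS} found the behaviour of the growth rate of $\E[D_n]$ as $\mathbf p\downarrow1/2$. Ding, He, Liang and Zheng \cite{DHLZ} proved that $\log D_n$ has bounded fluctuations, and that $n^{-1}\log D_n$ converges almost surely to the same rate.

\begin{lthe}\label{t:sp}
Let $\mathbf p\in(1/2,1)$. There is $\lambda\in[2\mathbf p,2)$ such that $\lambda^{-n}D_n$ converges, almost surely and in every $L^p$, to an almost surely positive limit. Equip $G_n$ with the graph distance and the probability measure proportional to the degrees. Then $\lambda^{-n}G_n$ converges almost surely in the GHP topology to a compact geodesic space of Hausdorff and Minkowski dimension $\log2/\log\lambda$.
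\end{lthe}

\subsubsection{Graphs grown by replacing vertices}

In the next two models, $G_0$ is a single vertex, and $G_{n+1}$ is obtained by replacing a uniformly chosen vertex of $G_n$.
\begin{itemize}
\item \emph{The Apollonian dual.} Every vertex has three half-edges; those of $G_0$ remain unmatched. The chosen vertex is replaced by a triangle, each vertex of which inherits one of its half-edges. Thus $G_n$ is the adjacency graph of the inner faces of the random Apollonian network \cite{ZYW}.
\item \emph{Vertex splitting.} Fix a finite connected multigraph $H$ with at least two vertices. The chosen vertex is replaced by a copy of $H$, and each of its half-edges moves to an independent uniform vertex of that copy. Related dynamics appear in \cite{DDJS,GH}.
\end{itemize}

\begin{lthe}\label{t:growth}
In each of these models there is a constant $\alpha\in(0,1)$ such that $n^{-\alpha}G_n$, with the graph distance and the uniform measure, converges almost surely in the GHP topology. The limit is a compact geodesic space of Hausdorff and Minkowski dimension $1/\alpha$.
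\end{lthe}

\subsection{Coupling and overview of the techniques}\label{ss:coupling}

\paragraph{The environment.} Given $\G$, let $J_1,J_2,\dots$ be independent with law $(S_i)$, and set $\omega=(\G,(J_j))$. Define an injection $\iota:P\to[K]\times P$ by
\[
\iota(\rho_a)=(i_a,\rho_a),\qquad \iota(j)=\big(i,\ \nu_i+\#\{j'\le j:J_{j'}=i\}\big)\quad\text{where }i=J_j .
\]
In piece $i$, the first $\nu_i$ samples thus serve as ports, and the others serve as samples of the glued space.

The \emph{environment} is a family $(\omega_\theta)$ of independent copies of $\omega$, indexed by the finite words on $\N$. Let $\F_n=\sigma(\omega_\theta:|\theta|<n)$. Let $\Theta_n$ be the $n$th generation of the tree in which $\theta$ has children $\theta1,\dots,\theta K_\theta$. Let $R_u$ and $S_u$ be the products of the scaling factors and of the masses along the branch leading to $u$, and set $w_u=R_u^\alpha$.

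\paragraph{Cells and paths.} Consider the vertex set $\Theta_n\times P$. The subset $\{u\}\times P$ is the \emph{cell} $u$, of \emph{level} $n$. By composing the maps $\iota$, we view $P$, and all ports of the rules $\G_\theta$ of the tree with $|\theta|<n$, as vertices. The links of $\G_\theta$ become edges, called links of \emph{generation} $|\theta|$, with lengths $w_\theta L_e$. Any two distinct points $a,b$ of a cell $u$ are joined by an \emph{inner edge} $(u;a,b)$. If the cells carry arrays $Z_u$, this edge has length $w_uZ_u(a,b)$.

We write $T_L^nZ$ for the resulting array of distances on $P$, and $T^nZ$ for the same array when all links are given length $0$. If the $Z_u$ are independent distance arrays of $\aleph$, independent of $\F_n$, then $T^n_LZ$ is a distance array of $\Phi^n(\aleph)$. Both operators are monotone and preserve exchangeability, and $T$ is homogeneous. Since distances are minima of linear forms,
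\begin{equation}\label{super}
T^n(Z+Z')\ge T^nZ+T^nZ',\qquad T_L^nZ\ge T_L^n0+T^nZ .
\end{equation}

Let $N_u$ be the number of sampled ports that lie in the cell $u$. They occupy its first $N_u$ samples. We call $P_{N_u}$ the set of \emph{terminals} of $u$, and set $t_u=k+N_u+2$.

A \emph{path} of level $n$ is a self-avoiding path between two distinct points $x,y\in P$ that has no two consecutive inner edges. Its vertices other than $x$ and $y$ are terminals, so it has at most $t_u$ vertices in $u$. There are finitely many paths from $x$ to $y$, and at least one of them, a \emph{geodesic}, realizes the distance. Geodesics are always chosen measurably. Sums over a path run over its inner edges.

For $j\le n$, deleting the links of generation less than $j$ cuts a path into subpaths. Those having at least one edge are its \emph{strands} of level $j$. A strand lies below a single $v\in\Theta_j$, and is a path of level $n-j$ for the environment $(\omega_{v\theta})_\theta$. There are at most $t_v$ strands below $v$. All strands except possibly the first and the last join two terminals.

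Let $q_p=\E[\sum_iR_i^{\alpha p}]$, so that $q_p<1$ when $\alpha p>1$. The number $N_u$ is at most the sum of $|\G_\theta|$ over the strict ancestors $\theta$ of $u$. Hence, by convexity and \eqref{H1},
\begin{equation}\label{basic}
\E\Big[\sum_{u\in\Theta_n}(t_uw_u)^p\Big]\le C_p\,(n+1)^p\,q_p^{\,n}\qquad(p\ge1).
\end{equation}
Also, $M_n:=\sum_{u\in\Theta_n}t_u$ has all moments for each $n$.

\paragraph{Processes.} Following Aldous and Bandyopadhyay \cite{AB}, we call \emph{process} a family $(Y_\theta)$ of exchangeable arrays, defined jointly with the environment, such that:
\begin{itemize}
\item each $Y_\theta$ is obtained by gluing $Y_{\theta1},Y_{\theta2},\dots$ according to $\omega_\theta$;
\item for each $n$, the \emph{subprocesses} $(\omega_{u\theta},Y_{u\theta})_\theta$, $u\in\N^n$, are iid and independent of $\F_n$.
\end{itemize}
We abbreviate $Y_\emptyset$ to $Y$. The law of $Y_\theta$ may depend on $|\theta|$. If it does not, the process is \emph{stationary}. By Kolmogorov's extension theorem, every solution of \eqref{fix} gives a stationary process. A process is
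\begin{itemize}
\item \emph{bounded} if $\sup_\theta\E[|Y_\theta|^p]<\infty$ for every $p$;
\item \emph{separating} if $\lim_{r\downarrow0}\sup_\theta\Pb(Y_\theta(a,b)\le r)=0$ for all $a\ne b$.
\end{itemize}
We write $\ell_Y(\gamma)$ for the length of a path $\gamma$ when the cells carry the arrays $Y_u$. A strand below $v$ with ends $a,b$ has length at least $w_vY_v(a,b)$.

\paragraph{Strategy.} We construct a solution by adding length, letting $\alpha$ decrease to $\ac$, and normalizing. This is in the spirit of the cut-off method of \cite{KKT}. The central new estimate is Lemma \ref{l:key}. It bounds the sum of independent costs along any path by a multiple of the length of the path, up to an exponentially small error. It implies that any two non-zero bounded processes are bi-Lipschitz equivalent, and that solutions are stable under iteration.

We then show that the two optimal Lipschitz constants agree. This scheme comes from the work of Gwynne and Miller \cite{GM} on the Liouville quantum gravity metric. We carry it out with two ideas from first-passage percolation: Kesten's variance bound along a geodesic \cite{Kes}, and local resampling as in van den Berg and Kesten \cite{vdBK}.

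\section{Proof of existence, uniqueness and convergence}\label{s:proofs}

Sections \ref{ss:bounded} to \ref{ss:conv} and Section \ref{s:geo} are written for general $k$. In them, \eqref{H2} serves only to verify three properties: the inequality $\ac>0$, and the properties (S) and (D) stated below.

Unless stated otherwise, $L=0$. The letter $p$ denotes an arbitrary number with $p\ge2$ and $\alpha p>1$. We write $\oo_n$ for non-negative random variables whose $L^p$ norms decay exponentially in $n$. They may change from line to line, but never depend on the path under consideration or on its ends. For a bounded process, \eqref{basic} shows that
\begin{equation}\label{epsn}
\eps_n:=\max_{u\in\Theta_n}t_uw_u(1+|Y_u|)
\end{equation}
decays exponentially in every $L^p$.

\subsection{Bounded processes}\label{ss:bounded}

\begin{llem}\label{l:bounded}
Let $Y$ be a bounded process.
\begin{enumerate}
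\item[(i)] The completion of $(P,Y)$ is almost surely compact and geodesic. The empirical measures of the samples converge to a measure with full support. The distance array of the resulting space has the law of $Y$.
\item[(ii)] The closure $\mathcal K$ of the set of laws of the subprocesses of $Y$ is compact and consists of laws of bounded processes. For each $\theta$, the mean diameter of the array at $\theta$ is continuous on $\mathcal K$.
\end{enumerate}
\end{llem}

\begin{proof}
(i) There are finitely many cells of level $n$. Each has diameter at most $\eps_n$ and contains an asymptotic proportion $S_u>0$ of the samples. This gives compactness, the convergence of the empirical measures, and full support. A geodesic of level $n$ has edges of length at most $\eps_n$, and each of its vertices is within $\eps_n$ of a sample. So approximate midpoints exist, and the compact completion is geodesic. Finally, a fixed number of points drawn from the $N$th empirical measure have distinct labels with probability tending to $1$. The last claim follows by exchangeability.

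(ii) The moment bounds give tightness, and they pass to limits by Fatou's lemma. Each entry of a glued array is a continuous function of $\omega$ and of the inputs, so limits of processes are processes. Let $A_{n,N}$ be the event that every cell of level $n$ contains one of the samples $1,\dots,N$. Its probability tends to $1$ as $N\to\infty$, and
\[
0\le |Y|-\max_{P_N\times P_N}Y\le2\eps_n+|Y|\one_{A_{n,N}^c}.
\]
Thus $\E|Y|$ is a uniform limit on $\mathcal K$ of the functions $\E[\max_{P_N\times P_N}Y]$, which are continuous by uniform integrability. The same argument applies at each $\theta$.
\end{proof}

\subsection{The critical exponent and the existence of a solution}

Let $a_n(\alpha)=\mean{T^n\I}$. This is a continuous non-increasing function of $\alpha$. Suppose that the inputs $Z_u$ are iid, exchangeable and independent of $\F_n$. A geodesic for $\I$ is $\F_n$-measurable, and measuring its length with the $Z_u$ gives
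\begin{equation}\label{jensen}
\mean{T^nZ}\le a_n\mean Z .
\end{equation}
In particular $a_{n+m}\le a_na_m$. For hierarchical graphs, this observation is attributed to Curien in \cite{KKT}. Define
\begin{equation}\label{defac}
\ac:=\inf\{\alpha>0:\ a_n(\alpha)<1\text{ for some }n\ge1\}.
\end{equation}
If $\alpha>\ac$, then $a_n(\alpha)\to0$. If $\ac>0$, then $a_n(\ac)\ge1$ for all $n$, by continuity.

Any two points are joined by a path of level $1$ with at most one inner edge in each piece. Hence $a_1(\alpha)\le\E[\sum_iR_i^\alpha]$ and $\ac\le1$. If for every pair of points such a path misses a piece with positive probability, then $a_1(1)<1$ and $\ac<1$. This is the case when $k\le1$, since with positive probability $K\ge2$ and both points lie in the same piece.

Let $V_{0,\theta}=0$, and let $V_{n+1,\theta}$ be $\I$ plus the gluing of the arrays $V_{n,\theta i}$ according to $\omega_\theta$. In short, $V_{n+1}=\I+TV_n$. These arrays increase with $n$ to limits $U^\alpha_\theta$. Follow a geodesic of level $m$ for $\I$. Each of its strands of level less than $m$ adds at most $1$, so
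\[
\mean{V_{n+m}}\le a_m\mean{V_n}+\sum_{j<m}\E[M_j].
\]
Therefore $\mean{U^\alpha}<\infty$ and $U^\alpha=\I+TU^\alpha$ whenever $\alpha>\ac$.

\begin{lpro}\label{p:exist}
If $\ac>0$, there is a stationary bounded process $X$ with exponent $\ac$ and $\mean X=1$.
\end{lpro}

\begin{proof}
Fix an integer $p\ge2$ with $p\ac>1$. The constants below do not depend on $n\ge1$ or on $\alpha\ge\ac$. The variable $\Delta=|V_n|\ge1$ has all moments. By monotonicity in $n$, we have $\Delta\le1+\sum_iR_i^\alpha\Delta_i$, where the $\Delta_i=|V_{n,i}|$ are independent copies of $\Delta$.

Expand the $p$th power of this sum. Given the rule, each term involving at least two different indices has expectation at most $\|\Delta\|_{p-1}^p$. Hence
\[
\|\Delta\|_p\le1+q_p^{1/p}\|\Delta\|_p+\|K\|_p\|\Delta\|_{p-1},
\]
and so $\|\Delta\|_p\le C\|\Delta\|_{p-1}$. Interpolating $L^{p-1}$ between $L^1$ and $L^p$ gives $\|\Delta\|_p\le C\|\Delta\|_1$.

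Two points of $P$ in the same cell $u\in\Theta_m$ are at $V_n$-distance at most $m+w_u|V_{n,u}|$. Thus
\[
\|\Delta\|_1\le(k+N)^2\mean{V_n}+2m+\big(2q_p^{m/p}+\Pb(A_{m,N}^c)^{1-1/p}\big)\|\Delta\|_p .
\]
Choose $m$, and then $N$, so that the last term is at most $\|\Delta\|_1/2$. Since $\mean{V_n}\ge1$, we get $\|\Delta\|_p\le C_p\mean{V_n}$. Letting $n\to\infty$ yields
\begin{equation}\label{apriori}
\big\||U^\alpha|\big\|_p\le C_p\mean{U^\alpha}\qquad(\alpha>\ac).
\end{equation}

By \eqref{super}, $U^\alpha\ge\sum_nT^n\I$. Since $a_n(\ac)\ge1$ for all $n$, it follows that $\mean{U^\alpha}\to\infty$ as $\alpha\downarrow\ac$. By \eqref{apriori}, the families $(\omega_\theta,U^\alpha_\theta/\mean{U^\alpha})_\theta$ have a subsequential limit in law. The added term $\I/\mean{U^\alpha}$ vanishes, so the limit is a stationary process with exponent $\ac$. It is bounded by \eqref{apriori}, and $\mean X=1$ by uniform integrability.
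\end{proof}

The next two proofs follow a sample through the scales. Fix a sample $x$ and a point $y\ne x$ of $P$. Let $u_n$ be the cell of level $n$ containing $x$. Let $\partial_n$ be the set of terminals of $u_n$, together with $y$ if it lies in $u_n$. Since $x$ is not an end of a link, every path of level $n$ from $x$ to $y$ begins with an inner edge from $x$ to $\partial_n$.

Any other sample of $u_n$ follows $x$ into $u_{n+1}$ with conditional probability $\varrho:=\E[\sum_iS_i^2]<1$. Consequently, for every $m\ge1$,
\begin{equation}\label{drift}
\E[N_{u_{n+m}}\mid\F_n]\le\varrho N_{u_n}+\frac{\E|\G|}{1-\varrho}.
\end{equation}

\begin{lpro}\label{p:positive}
Under \eqref{H2}, we have $\ac>0$.
\end{lpro}

\begin{proof}
Let $m$ and $B$ be large integers. For $n$ a multiple of $m$, the \emph{window} at $n$ is the graph of level $m$ built from the environment below $u_n$. Its cells other than $u_{n+m}$ are its \emph{side cells}. Call the window a \emph{barrier} if
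\begin{enumerate}
\item[(a)] every path in it from $x$ to $\partial_n$ has an inner edge in a side cell;
\item[(b)] the sum of $t_v$ over its cells $v\in\Theta_{n+m}$ is at most $B$.
\end{enumerate}

\emph{There are infinitely many barriers.} By \eqref{drift}, there is $N_0$, independent of $m$, such that $(N_{u_{jm}})_j$ has drift at most $-1$ above $N_0$. So it almost surely visits $[0,N_0]$ infinitely often.

Suppose that $N_{u_n}\le N_0$. Let $\Lambda$ consist of $\partial_n$ and the vertices joined to it using only links of the window. The last inner edge of a path from $x$ to $\partial_n$ ends in $\Lambda$. Thus (a) holds if $u_{n+m}$ does not meet $\Lambda$.

If $k=1$, then by \eqref{H2}, with a fixed positive probability, the first rule of the window sends $x$ to a piece whose root is not in the $\Gamma$-component of the root of $u_n$. If $k=0$ we impose no condition. Links of later generations never touch earlier samples. So, within this piece, $\Lambda$ contains only samples of $\partial_n$ and sampled ports of the first rule. The expected number of these that lie in $u_{n+m}$ is at most $(N_0+1+\E|\G|)\varrho^{m-1}$.

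We can therefore fix $m$, and then $B$, so that the conditional probability of a barrier is bounded below on $\{N_{u_n}\le N_0\}$. The conditional Borel--Cantelli lemma gives the claim.

\emph{Barriers force growth.} Let $\eta=1/(6B^4)$. Choose $n_0$ such that three barriers are completed before level $n_0$ with probability at least $1-\eta/4$. Then choose $\alpha>0$ so small that, with probability at least $1-\eta/4$, all cells of level at most $n_0$ have $w_v\ge3/4$. Suppose that $\ac=0$, so that $U=U^\alpha$ is finite. Set
\[
\varphi(s)=\max_{a\ne b}\Pb(U(a,b)<s).
\]

Assume that $\varphi(s)\le\eta$. Call a barrier \emph{effective} if, in each of its side cells $v$, any two distinct points among the terminals and $y$ are at $U_v$-distance at least $s$. Given all the windows, the arrays $U_v$ of all side cells are independent copies of $U$. So barriers fail to be effective independently, each with probability at most $B^2\eta$. At least two of the first three are then effective, except with probability at most $3B^4\eta^2=\eta/2$.

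Let $\delta_n=w_{u_n}U_{u_n}(x,\partial_n)$. Since $U\ge T^mU$, we have $\delta_n\ge\delta_{n+m}$. At an effective barrier whose cells have weights at least $3/4$, we have $\delta_n\ge\delta_{n+m}+3s/4$. Hence $U(x,y)\ge\delta_0\ge3s/2$ with probability at least $1-\eta$.

As $k\le1$, every pair of distinct points contains a sample. Up to exchangeability there are at most two such pairs, and we choose the constants for both. We have shown that $\varphi(s)\le\eta$ implies $\varphi(3s/2)\le\eta$. But $\varphi(1)=0$ and $\varphi(s)\to1$ as $s\to\infty$, a contradiction.
\end{proof}

\subsection{Distinct points are at positive distance}

\begin{llem}\label{l:zeroone}
Let $Y$ be a process, with any exponent $\alpha>0$ and any lengths. Suppose that the laws of the $Y_\theta$ form a tight family, and that for every $N$,
\[
s_N:=\inf_\theta\Pb\big(Y_\theta(N,a)>0\text{ for all }a\in P_{N-1}\big)>0 .
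\]
Then $Y(x,y)>0$ almost surely for every sample $x$ and every $y\ne x$.
\end{llem}

\begin{proof}
Let $\mathcal H_n$ be generated by $\omega_{u_0},\dots,\omega_{u_{n-1}}$ and by the arrays $Y_v$ of the siblings $v$ of $u_1,\dots,u_n$. This is a filtration, and $Y_{u_n}$ is independent of $\mathcal H_n$.

Replacing $Y_{u_n}$ by $0$ turns $Y(x,y)$ into an $\mathcal H_n$-measurable variable. It changes its value by at most $w_{u_n}\max_{a\in\partial_n}Y_{u_n}(x,a)$, as one sees by considering the last visit of a path to $u_n$. This bound tends to $0$ in probability, by \eqref{basic}, \eqref{drift} and tightness. So $Y(x,y)$ is $\mathcal H_\infty$-measurable.

Since every path begins with an inner edge from $x$ to $\partial_n$, exchangeability gives
\[
\Pb(Y(x,y)>0\mid\mathcal H_n)\ge s_{N_{u_n}+2}.
\]
By \eqref{drift} and Fatou's lemma, $\liminf_nN_{u_n}<\infty$, so the right side does not tend to $0$. By L\'evy's zero-one law, the left side tends to $\one_{\{Y(x,y)>0\}}$.
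\end{proof}

For pairs of marks we need the following property, which is void when $k\le1$.
\begin{itemize}
\item[(S)] If $Y$ is a bounded process with $\inf_\theta\E|Y_\theta|>0$, then distinct marks are almost surely at positive $Y$-distance.
\end{itemize}

\begin{llem}\label{l:sep}
Under {\rm(S)}, every bounded process with $\inf_\theta\E|Y_\theta|>0$ is separating.
\end{llem}

\begin{proof}
The compact set $\mathcal K$ of Lemma \ref{l:bounded} is stable under taking subprocesses. Each process $Y'$ with law in $\mathcal K$ satisfies $\inf_\theta\E|Y'_\theta|>0$.

On the event $\{|Y'|>0\}$, the completion is geodesic and not a point, hence infinite. As the samples are dense, we can find $N$ of them at positive distance from each other and from the marks. By exchangeability, the event in the definition of $s_N$ has positive probability for $Y'$. This event is open, so its probability is lower semicontinuous, and thus bounded below on $\mathcal K$.

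Lemma \ref{l:zeroone} and (S) now give $Y'(a,b)>0$ almost surely, for all $a\ne b$ and all laws in $\mathcal K$. The functions $\Pb(Y'(a,b)\le r)$ are upper semicontinuous on $\mathcal K$ and decrease to $0$ as $r\downarrow0$. By Dini's theorem, they do so uniformly.
\end{proof}

\subsection{Summing costs along a path}

Let $Y$ be a process. A family of \emph{costs} of level $n$ is a family $(f_u)_{u\in\N^n}$ of non-negative variables such that the pairs formed by $f_u$ and the subprocess at $u$ are iid and independent of $\F_n$. The cost $f_u$ may depend on $Y_u$ in any way. We write $\|f\|_p$ for the common $L^p$ norm, and
\[
f(\gamma)=\sum_{(u;a,b)\in\gamma}w_uf_u .
\]

\begin{llem}\label{l:key}
Let $Y$ be a separating process, with any exponent $\alpha>0$ and any lengths. There are $A<\infty$ and $\vartheta<1$ with the following property. For every $n$ and all costs of level $n$ in $L^p$, there is a variable $e\ge0$ with $\|e\|_p\le A\vartheta^n\|f\|_p$ such that
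\[
f(\gamma)\le A\|f\|_p\,\ell_Y(\gamma)+e\qquad\text{for every path $\gamma$ of level $n$.}
\]
The same constants work for all subprocesses of $Y$.
\end{llem}

\begin{proof}
For $|\theta|\le n$ and $C\ge0$, let
\[
e_\theta(C)=\sup_\gamma\big(f(\gamma)-C\ell_Y(\gamma)\big)_+ ,
\]
where $\gamma$ runs over the paths of level $n-|\theta|$ of the subprocess at $\theta$, and weights are computed relative to $\theta$. We shall find $m$ and $B$, independent of $n$, $f$, $\theta$, $C$ and $\delta>0$, such that for $|\theta|+m\le n$,
\begin{equation}\label{halve}
\|e_v(C)\|_p\le\delta\ \text{ for }|v|=|\theta|+m
\quad\Longrightarrow\quad
\|e_\theta(C+B\delta)\|_p\le\delta/2 .
\end{equation}

This suffices. Indeed, at depth $m\lfloor n/m\rfloor$ we have $\|e_v(0)\|_p\le\delta_0:=\|f\|_p\max_{j<m}\|M_j\|_p$. Applying \eqref{halve} repeatedly, and summing the geometric increments of $C$, gives
\[
\|e_\emptyset(2B\delta_0)\|_p\le2^{-\lfloor n/m\rfloor}\delta_0 .
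\]

We prove \eqref{halve}, taking $\theta=\emptyset$ to simplify notation. For $v\in\Theta_m$, write $e_v=e_v(C)$. Let $\sigma_v$ be the least $Y_v$-distance between two distinct terminals of $v$, with $\min\emptyset=\infty$. Call $v$ \emph{bad} if $e_v>B\delta\sigma_v$.

A strand below $v$ with ends $a,b$ contributes at most $w_v(e_v-B\delta Y_v(a,b))$ to $f(\gamma)-(C+B\delta)\ell_Y(\gamma)$. This is non-positive if $a,b$ are terminals and $v$ is not bad. The links between strands also contribute non-positive amounts. Hence
\begin{align*}
e_\emptyset(C+B\delta)&\le2\max_vw_ve_v+\sum_{v\text{ bad}}t_vw_ve_v\\
&\le2\max_vt_vw_ve_v+\sum_vt_ve_v\one_{\{\text{some }v'\ne v\text{ is bad}\}} .
\end{align*}
In the second line, the case of a single bad cell has been absorbed into the maximum.

The first term has $L^p$ norm at most $2\delta\,\E[\sum_v(t_vw_v)^p]^{1/p}$. By \eqref{basic}, we can fix $m$ so that this is at most $\delta/4$.

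Given $\F_m$, the pairs $(e_v,\sigma_v)$ are independent. By Markov's inequality, each cell is bad with conditional probability at most $\pi_B(M_m)$, where
\[
\pi_B(N):=B^{-p/2}+\sup_\theta\Pb\Big(\min_{a\ne b\in P_N}Y_\theta(a,b)<B^{-1/2}\Big).
\]
In each summand of the second term, $e_v$ is conditionally independent of the indicator. By the conditional Minkowski inequality, the second term has $L^p$ norm at most
\[
\delta\,\E\big[M_m^p\,\big(1\wedge M_m\pi_B(M_m)\big)\big]^{1/p}.
\]
Since $Y$ is separating, $\pi_B(N)\to0$ as $B\to\infty$ for each $N$. By dominated convergence, the last display is at most $\delta/4$ for $B$ large.
\end{proof}

Given $N$ and the ends $x,y$ of a path, call a cell \emph{$N$-regular} if $N_u\le N$ and it contains neither $x$ nor $y$. The next lemma shows that the other cells carry little length.

\begin{llem}\label{l:regular}
Let $Y$ be bounded and separating, and let $\eta>0$. There is $N$, valid for all subprocesses, such that every path $\gamma$ of level $n$ satisfies
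\[
\sum_{(u;a,b)\in\gamma}w_u|Y_u|\,\one_{\{u\text{ is not $N$-regular}\}}\le\eta\,\ell_Y(\gamma)+\oo_n .
\]
If the rule has no sampled ports, one can take $N=0$.
\end{llem}

\begin{proof}
The cells containing $x$ or $y$ contribute at most $2\eps_n$. It is therefore enough to prove that
\begin{equation}\label{crowd}
\sum_{(u;a,b)\in\gamma}w_uN_u|Y_u|\le C\ell_Y(\gamma)+\oo_n .
\end{equation}
Write $N_u=\sum_{j=1}^nN_u^{(j)}$, where $N_u^{(j)}$ counts the ports created by the ancestor $v$ of $u$ at depth $n-j$. The sum of $N_u^{(j)}$ over all $u$ below $v$ is at most $|\G_v|$. So one strand below $v$ contributes at most $w_vg_v$ to $\sum_\gamma w_uN_u^{(j)}|Y_u|$, where $g_v=|\G_v|\,\eps_j^{(v)}$ and $\eps_j^{(v)}$ is the variable \eqref{epsn} for the subprocess at $v$.

By the Cauchy--Schwarz inequality, $\|g\|_p\le C\vartheta^j$, after increasing $\vartheta<1$ if needed. Replacing each strand by one inner edge gives a path of level $n-j$ that is no longer than $\gamma$. Apply Lemma \ref{l:key} to this path, with the costs $g$. The $j$th sum is then at most $C\vartheta^j\ell_Y(\gamma)$, plus an error of $L^p$ norm at most $C\vartheta^n$. Summing over $j$ proves \eqref{crowd}.
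\end{proof}

\begin{llem}\label{l:endo}
If $Y$ is bounded and separating, then each $Y_\theta$ is a measurable function of the environment $(\omega_{\theta u})_u$. If $Y'$ is another such process on the same environment, then the pair $(Y_\theta,Y'_\theta)$ is jointly exchangeable.
\end{llem}

\begin{proof}
Take $\theta=\emptyset$. Let $m_u\le t_u$ be the number of inner edges in $u$ of a geodesic of level $n$ from $x$ to $y$. Replacing $Y_u$ by an independent copy $\tilde Y_u$ increases $Y(x,y)$ by at most $m_uw_u|\tilde Y_u|$. Apply \eqref{ES} conditionally on $\F_n$, and then Lemma \ref{l:key} with $f=1$:
\[
\E\big[\operatorname{Var}(Y(x,y)\mid\F_n)\big]\le C\,\E\Big[\sum_u(m_uw_u)^2\Big]\le C\,\E\big[\eps_n(AY(x,y)+\oo_n)\big]\longrightarrow0 .
\]
This proves the first claim. It also shows that $T^n\tilde Y\to Y$ entrywise in $L^2$, when all the inputs $\tilde Y_u$ are fresh independent copies. Do the same for $Y'$, with independent inputs. The pair $(T^n\tilde Y,T^n\tilde Y')$ is jointly exchangeable, and so is its limit.
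\end{proof}

\subsection{Uniqueness}

We first show that a strict inequality in some small cells propagates to all pairs of points.

\begin{llem}\label{l:strict}
Let $Y$ be bounded and separating. There are $N$ and $r>0$ with the following property. Let $Y'$ be a bounded separating process on the same environment, with $Y'_\theta\le Y_\theta$ for all $\theta$. Let $\beta>0$, and suppose that for infinitely many depths $|u|$ the event
\[
E_u=\big\{Y'_u(a,b)+\beta\le Y_u(a,b)\le r\ \text{ for all distinct }a,b\in P_N\big\}
\]
has probability at least $\beta$. Then there is $\eta>0$ such that $Y'_\theta\le(1-\eta)Y_\theta$ almost surely for all $\theta$.
\end{llem}

\begin{proof}
Take $N$ from Lemma \ref{l:regular}, applied with the constant $1/4$. Choose $r$ and $M$ so that the costs $f_u=r+|Y_u|\one_{\{|Y_u|>M\}}$ satisfy $A\|f\|_p\le1/4$ at every level.

Fix $x\ne y$, and let $\gamma$ be a $Y$-geodesic of level $n$ between them. Call a cell \emph{essential} if it is $N$-regular and contains an inner edge $(u;a,b)$ of $\gamma$ with $Y_u(a,b)>r$. By Lemmas \ref{l:key} and \ref{l:regular}, the edges of $\gamma$ in essential cells with $|Y_u|\le M$ have total length at least $Y(x,y)/2-\oo_n$. Thus
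\begin{equation}\label{ess}
\sum_{u\text{ essential}}w_u\ge c_1Y(x,y)-\oo_n,\qquad c_1:=\frac1{2M(k+N+2)} .
\end{equation}

Let $d_u^\infty$ be the least $Y$-length of a path from $x$ to $y$ with no inner edge in $u$, or $\infty$ if there is none. Let $d_u^0$ be the distance from $x$ to $y$ when $Y_u$ is replaced by $0$. Define
\[
B_u=\{u\text{ is $N$-regular and }d_u^\infty>d_u^0+rw_u\}.
\]
This event has three properties.
\begin{itemize}
\item It is determined by $\F_n$ and the arrays $Y_v$ with $v\ne u$. So it is independent of $E_u$ given $\F_n$.
\item It holds when $u$ is essential, because then $d_u^0+rw_u<Y(x,y)\le d_u^\infty$.
\item On $B_u\cap E_u$, the geodesic $\gamma$ has an inner edge in $u$. Indeed, take a path realizing $d_u^0$, and join its first and last vertices in $u$ directly. This gives $Y(x,y)\le d_u^0+rw_u<d_u^\infty$.
\end{itemize}
Measuring $\gamma$ with $Y'$ and using the third property, we get
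\[
Y(x,y)-Y'(x,y)\ge\beta\sum_{u\in\Theta_n}w_u\one_{B_u}\one_{E_u}.
\]
Suppose that $\Pb(E_u)\ge\beta$ at depth $n$. The first two properties and \eqref{ess} then give
\[
\E[Y(x,y)-Y'(x,y)\mid\F_n]\ge\beta^2\,\E[c_1Y(x,y)-\oo_n\mid\F_n].
\]
Let $n\to\infty$ along such depths. By Lemma \ref{l:endo} and martingale convergence, $Y-Y'\ge\beta^2c_1Y$. The same argument applies to every subprocess, with the same constants.
\end{proof}

For the rest of this subsection and the next, assume that $\alpha=\ac>0$ and that (S) holds. Let $X$ be the process of Proposition \ref{p:exist}. By Lemmas \ref{l:sep} and \ref{l:endo}, it is separating and is a function of the environment. It is thus defined jointly with any other process. The last property we need is a dichotomy.

\begin{itemize}
\item[(D)] Let $0<c<C$, and let $Y$ be a process with $cX_\theta\le Y_\theta\le CX_\theta$ for all $\theta$. For all $N$ and $r>0$, there is $\beta>0$ such that, for each $\theta$, the following event has probability at least $2\beta$: we have $X_\theta\le r$ on $P_N$, and one of the two functions $CX_\theta-Y_\theta$ and $Y_\theta-cX_\theta$ is at least $\beta$ on all pairs of distinct points of $P_N$.
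\end{itemize}
If the rule has no sampled ports, we require this only for $N=0$.

\begin{llem}\label{l:D}
Property {\rm(D)} holds when $k\le1$.
\end{llem}

\begin{proof}
We drop the index $\theta$. Write $Q=Y/X\in[c,C]$ and $g=(C-c)/4$. Choose $\tau\in(0,1/2)$ with $2C\tau/(1-\tau)\le g$. For distinct points $o,z,z'$, the triangle inequalities for $X$ and $Y$ give
\begin{equation}\label{ratio}
X(o,z')\le\tau X(o,z)\quad\Longrightarrow\quad|Q(z,z')-Q(z,o)|\le g .
\end{equation}

Let $o$ be the root if $k=1$, and the sample $1$ if $k=0$. The completion of $(P,X)$ is geodesic and not a point, and the samples are dense in it. So there are almost surely samples $z_1,\dots,z_{2N}$ with
\[
X(o,z_1)\le r/2,\qquad 0<X(o,z_{j+1})\le\tau X(o,z_j).
\]
Choose $N'$ and $\beta'>0$ such that, with probability at least $1/2$, they can be found in $[N']$ with $X(o,z_{2N})\ge2\beta'$. These constants do not depend on $\theta$, because $X$ is stationary.

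At least $N$ of the ratios $Q(z_j,o)$ lie on the same side of $(c+C)/2$. Consider the set formed by $o$ and $N$ such samples. Its distinct points have $X$-distances in $[\beta',r]$. By \eqref{ratio}, either $Q\le C-g$ on all its pairs, or $Q\ge c+g$ on all its pairs. By the joint exchangeability of Lemma \ref{l:endo}, the set $P_N$ has these properties with probability at least $\frac12\binom{N'}N^{-1}$. This proves (D) with $\beta=\min\{g\beta',\frac14\binom{N'}{N}^{-1}\}$.
\end{proof}

\begin{lpro}\label{p:liouville}
Assume {\rm(D)}. For every bounded process $Y$, stationary or not, there is a constant $c\ge0$ such that $Y_\emptyset=cX_\emptyset$ almost surely.
\end{lpro}

\begin{proof}
We may assume that $\E|Y_\emptyset|>0$. Apply Lemma \ref{l:key} to $X$ and its geodesics, with the costs $f_u=|Y_u|$ of level $n$. This gives
\[
Y_\emptyset\le A\|f\|_pX_\emptyset+e,\qquad\|e\|_p\le A\vartheta^n\|f\|_p .
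\]
Letting $n\to\infty$, and doing the same for subprocesses, we find $C<\infty$ with $Y_\theta\le CX_\theta$ for all $\theta$.

The same display shows that $\||Y_u|\|_p$ is bounded below, uniformly in $u$. As the $L^{2p}$ norms are bounded above, interpolation gives $\inf_u\E|Y_u|>0$. By Lemma \ref{l:sep}, $Y$ is separating. We can thus exchange the roles of $X$ and $Y$, and find $c>0$ with $cX_\theta\le Y_\theta$ for all $\theta$.

Let $c$ and $C$ now be the optimal deterministic constants in these inequalities, and suppose that $c<C$. Apply (D) with $N$ large enough and $r$ small enough for Lemma \ref{l:strict} to apply to both $CX$ and $Y$. One of the two alternatives in (D) has probability at least $\beta$ at infinitely many depths. In the first case, Lemma \ref{l:strict} gives $Y_\theta\le(1-\eta)CX_\theta$ for all $\theta$. In the second, it gives $cX_\theta\le(1-\eta)Y_\theta$ for all $\theta$. Both contradict optimality.
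\end{proof}

\subsection{Convergence of the iterates}\label{ss:conv}

In the next lemma, $Z$ is a random array coupled in any way with the environment. In $T^nZ$, the pairs $(Z_u,(\omega_{u\theta})_\theta)$ are independent copies of this coupling, independent of $\F_n$.

\begin{llem}\label{l:stable}
\begin{enumerate}
\item[(i)] For $c\ge0$, if $\delta:=\|\sup(Z-cX)_+\|_p$ is finite, then $T^nZ\le(c+A\delta)X+\oo_n$.
\item[(ii)] For each $\eta\in(0,1)$ there are $N$ and $\delta>0$, not depending on $Z$, such that
\[
\Pb(Z\ge X-\delta\text{ on }P_N)\ge1-\delta\quad\Longrightarrow\quad T^nZ\ge(1-\eta)X-\oo_n .
\]
\end{enumerate}
\end{llem}

\begin{proof}
For (i), apply Lemma \ref{l:key} to the $X$-geodesics, with $f_u=\sup(Z_u-cX_u)_+$.

For (ii), take $N$ from Lemma \ref{l:regular}, applied to $X$ and $\eta/2$. Let $f_u=\delta$ if $Z_u\ge X_u-\delta$ on $P_N$, and $f_u=|X_u|$ otherwise. Then $\|f\|_p\le\delta+\delta^{1/(2p)}\||X|\|_{2p}$, so $A\|f\|_p\le\eta/2$ for small $\delta$. An edge in an $N$-regular cell satisfies $X_u(a,b)-Z_u(a,b)\le f_u$. By Lemmas \ref{l:key} and \ref{l:regular}, every path therefore has $\ell_X(\gamma)-\ell_Z(\gamma)\le\eta\ell_X(\gamma)+\oo_n$. Take for $\gamma$ a $Z$-geodesic.
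\end{proof}

If $Z$ is almost surely positive off the diagonal, then a large multiple of $Z$ satisfies the condition in (ii). So in that case there is $c>0$ with
\begin{equation}\label{lower}
T^nZ\ge cX-\oo_n .
\end{equation}

\begin{lpro}\label{p:conv}
Assume {\rm(D)}. Let the inputs $Z_u$ be iid exchangeable arrays, independent of the environment, with $\mean Z<\infty$. Then there is $c\ge0$ such that $T^nZ\to cX$ entrywise in probability. If $Z$ is almost surely positive off the diagonal, then $c>0$. If $|Z|$ has all moments, then the convergence is uniform on $P\times P$, almost surely and in every $L^p$.
\end{lpro}

\begin{proof}
By Lemma \ref{l:stable}(i), $T^n\I\le AX+\oo_n$. Let $\gamma$ be a geodesic for $\I$ from $x$ to $y$, and split $\ell_Z(\gamma)$ by truncating the entries of $Z$ at $M$. Given $\F_n$, the truncated part has mean at most $\mean Z\,T^n\I(x,y)$, and variance at most $M^2\max_u(t_uw_u)\,T^n\I(x,y)$. This variance tends to $0$ in probability. The remainder has conditional mean at most $\max_{a,b}\E[(Z(a,b)-M)_+]\,T^n\I(x,y)$. Letting $n\to\infty$ and then $M\to\infty$, we get
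\begin{equation}\label{lln}
\big(T^nZ(x,y)-A\mean ZX(x,y)\big)_+\longrightarrow0\quad\text{in probability.}
\end{equation}

Let $Z^n_\theta$ be the array obtained at $\theta$ when the inputs are placed at depth $n$, with $Z^n_\theta=0$ for $|\theta|>n$. The bound \eqref{lln} holds at each $\theta$, so the families $(\omega_\theta,X_\theta,Z_\theta^n)_\theta$ are tight. In any subsequential limit $(\omega_\theta,X_\theta,Y_\theta)_\theta$, the family $Y$ is a process with $Y_\theta\le A\mean ZX_\theta$. It is therefore bounded, and $Y_\emptyset=cX_\emptyset$ by Proposition \ref{p:liouville}. So $T^nZ\to cX$ in probability along the subsequence.

Suppose that $c>0$ and let $\eta\in(0,1)$. For a large $n_0$ in the subsequence, the array $T^{n_0}Z/c$ satisfies the condition of Lemma \ref{l:stable}(ii). Hence, along the full sequence,
\begin{equation}\label{below}
T^nZ\ge(1-\eta)cX-\oo_n .
\end{equation}
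Every other subsequential constant is thus at least $c$. So all these constants are equal, and the full sequence converges. The claim on positivity follows from \eqref{lower}.

Suppose finally that $|Z|$ has all moments. Lemma \ref{l:stable}(i) with $c=0$ shows that $|T^nZ|$ is bounded in every $L^p$. On the event $A_{m,N}$, for $n\ge m$,
\[
\sup|T^nZ-cX|\le\max_{P_N\times P_N}|T^nZ-cX|+2\max_{u\in\Theta_m}w_u\big(|Z_u^n|+c|X_u|\big).
\]
The last term has $L^p$ norm $O(q_p^{m/p})$, uniformly in $n$. So the left side tends to $0$ in probability, and hence in every $L^p$. Lemma \ref{l:stable}(i), applied to $T^{n_0}Z$ for large $n_0$, now gives $T^nZ\le(c+\eta)X+\oo_n$. Since $\oo_n\to0$ almost surely, this bound and \eqref{below} give almost sure uniform convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conv} and Theorem \ref{t:main}(i)]
Under \eqref{H2}, we have shown that $\ac\in(0,1)$ and that (S) and (D) hold. Let $\X$ be the space associated with $X$ by Lemma \ref{l:bounded}. Since $X$ is stationary, the laws of the spaces $c\X$ solve \eqref{fix}. Since $X$ is separating, the law of $\X$ is non-trivial.

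Proposition \ref{p:conv}, applied to the distance array of $\aleph$, gives the convergence in $\kgp$ and the criterion for $c>0$. In particular, every solution in $\M$ is the law of some $c\X$.

In the compact case, match the points of $(P,T^nZ)$ and $(P,cX)$ that have the same label. The closure of this relation is a correspondence between the completions, with distortion $\sup|T^nZ-cX|$. It supports a coupling of the empirical measures, hence also a coupling of their limits. So the GHP distance tends to $0$.
\end{proof}

\subsection{Other exponents, and added length}

In this subsection, $X$ still denotes the process with exponent $\ac$ and $L=0$. We write $T_c$ for the operator $T$ with exponent $\ac$.

\begin{proof}[Proof of Theorem \ref{t:main}(ii) and (iii)]
Part (ii) follows from \eqref{jensen}, since $a_n(\alpha)\to0$.

For (iii), let $Y$ be the stationary process of a non-trivial solution. With positive probability the support of the measure contains two distinct points, and one of them is not a mark. Placing sample $N$ near that point, and the samples $1,\dots,N-1$ near the other, shows that $s_N>0$. By Lemma \ref{l:zeroone}, $Y$ is positive off the diagonal. By \eqref{lower},
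\[
Y=T^nY\ge\Big(\max_{u\in\Theta_n}R_u\Big)^{\alpha-\ac}T_c^nY\ge\Big(\max_{u\in\Theta_n}R_u\Big)^{\alpha-\ac}(cX-\oo_n).
\]
The right side tends to infinity off the diagonal, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:length}]
The arrays $T_L^n0$ increase to a limit $U$, which is a function of the environment and may be infinite. Every process dominates $U$. So $U$ is finite whenever \eqref{fix} has a solution.

If $U$ is finite, it defines a stationary process, and this process is separating. Indeed, by \eqref{H3}, with positive probability the links of length zero split the pieces into several groups, and sample $N$ falls in a group containing no point of $P_{N-1}$. Thus $s_N>0$, and Lemma \ref{l:zeroone} applies.

\emph{The case $\alpha\le\ac$.} Suppose that $U$ is finite. It is then positive off the diagonal. So, for $m$ large, a multiple of $Z=T_L^m0$ satisfies the condition of Lemma \ref{l:stable}(ii) with $\eta=1/2$. Hence $T_c^nZ\ge cX-\oo_n$ for some $c>0$. By \eqref{super},
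\[
U\ge\sum_{j\ge0}T^{jm}Z\ge\sum_{j\ge0}T_c^{jm}Z=\infty
\]
off the diagonal. This contradiction shows that there is no solution.

\emph{The case $\alpha>\ac$.} Choose $m$ with $a_m<1$. The links of the first $m$ generations have finite expected total length. As in \eqref{jensen}, we get $\mean{T_L^{n+m}0}\le a_m\mean{T_L^n0}+C$, and so $\mean U<\infty$.

The array $T^n_L0$ is the distance array of a finite space, with mass $S_u$ at the cell $u$. Given the rules and the successive cells of all ports, the samples follow independent branches of the tree, each with the law giving mass $S_u$ to $u$. The arrays $T_L^n0$ are thus sampled from increasing pseudometrics on this fixed probability space of branches. These pseudometrics converge in $L^1$, as do the distances to the root. So the finite spaces converge in $\kgp$ to a space with distance array $U$. Its law is a solution in $\M$.

Let $\gamma_n$ be a $U$-geodesic of level $n$ from $x$ to $y$, and fix $j\le n$. Its links of generation less than $j$ have total length at least $T_L^j0(x,y)$. So its strands of level $j$ have total length at most $(U-T_L^j0)(x,y)$. Apply Lemma \ref{l:key} with $f=1$ to each strand:
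\[
\sum_{(u;a,b)\in\gamma_n}w_u\le A\,(U-T_L^j0)(x,y)+\sum_{v\in\Theta_j}t_ve_v,\qquad\|e_v\|_p\le A\vartheta^{n-j}.
\]
Letting $n\to\infty$ and then $j\to\infty$, we see that the left side tends to $0$ in probability.

Now let the $Z_u$ be distance arrays of $\aleph\in\M$, independent of the environment. Then
\[
T_L^n0(x,y)\le T_L^nZ(x,y)\le U(x,y)+\sum_{(u;a,b)\in\gamma_n}w_uZ_u(a,b).
\]
Given the environment, the last sum has mean at most $\mean Z\sum_{\gamma_n}w_u$. So $T_L^nZ\to U$ in probability. This proves attractiveness, and hence uniqueness in $\M$.
\end{proof}

\section{Proof of the geometric properties}\label{s:geo}

\begin{proof}[Proof of Theorem \ref{t:geo}]
Here $\alpha=\ac$. The process $X$ is bounded and separating. Together with Lemma \ref{l:bounded}, this gives everything except the dimensions.

An infinite branch $\xi$ of the tree defines a point $\pi(\xi)\in\X$, the limit of samples chosen in its successive cells. The map $\pi$ is continuous and onto. The image of the set of branches through $u$ has diameter at most $w_u|X_u|$.

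\paragraph{Upper bound.} For $s>1/\alpha$, the variable
\[
\Sigma_s:=\sum_n\sum_{u\in\Theta_n}K_u(w_u|X_u|)^s
\]
has mean $\E[K|X|^s]\sum_nq_s^n<\infty$. Cover $\X$ by taking, on each branch, the first cell with $w_u|X_u|\le r$. Each such cell is either $\emptyset$ or a child of a cell $v$ with $w_v|X_v|>r$. So there are at most $1+\Sigma_sr^{-s}$ of them, and the upper Minkowski dimension is at most $1/\alpha$.

\paragraph{Lower bound.} As in \cite{BS,Izi}, we use a measure built from the scaling factors. The martingale $\sum_{u\in\Theta_n}R_u$ is bounded in $L^2$, since $\E[\sum_iR_i^2]<1$ and $\E[K^2]<\infty$. Its limit $W$ has mean $1$. The number $\Pb(W=0)<1$ is a fixed point of the generating function of $K$. Since $K\ge1$ and $\Pb(K\ge2)>0$, it equals $0$.

Let $W_u$ be the corresponding limit for the subtree at $u$. Let $\bar\mu$ be the measure that gives mass $R_uW_u$ to the set of branches through $u$. Consider the probability measure $\Pb^*=\Pb(d\omega)\,\bar\mu(d\xi)$, and let $\xi_n$ be the cell of level $n$ on $\xi$.

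We use the spinal decomposition \cite{Lyo}. Under $\Pb^*$, the triples made of $\omega_{\xi_n}$, the index $i$ of the child $\xi_{n+1}$, and the environments below the other children, are iid. The first two components have law $R_i\,\Pb(d\omega)$. In particular, $W_{\xi_n}$ has mean $\E[W^2]$, and $\Pb^*$-almost surely
\begin{equation}\label{rates}
\frac{\log R_{\xi_n}}n\to\E\Big[\sum_iR_i\log R_i\Big]\in(-\infty,0),\qquad\limsup_n\frac{\log W_{\xi_n}}n\le0 .
\end{equation}

Extend the iid sequence to $n\in\mathbb Z$. Let $N_n^*$ be the number of sampled ports, from all generations in $(-\infty,n)$, that lie in $\xi_n$. A port follows the spine for one more step with probability $\E[\sum_iR_iS_i]<1$, so $N_n^*$ is finite. Moreover $N_n^*\ge N_{\xi_n}$ for $n\ge0$.

In the completion of $(P,X_{\xi_n})$, let $\Delta_n$ be the distance from the point defined by $\xi$ to the set $P_{N_n^*}$. The sequence $(\Delta_n)$ is a stationary function of an iid sequence, so it is ergodic. Since $\X$ is infinite, for each $N$ some cell lies at positive distance from $P_N$, and every cell has positive $\bar\mu$-mass. As $N_0^*$ is independent of the triples with $n\ge0$, we get $\Pb^*(\Delta_0>\delta)>0$ for some $\delta>0$. By the ergodic theorem, the successive times $n_j\ge0$ with $\Delta_{n_j}>\delta$ satisfy $n_{j+1}/n_j\to1$.

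A path can leave a cell only through a terminal. So a branch $\xi'$ that avoids $\xi_{n_j}$ satisfies $d(\pi(\xi),\pi(\xi'))>\delta R_{\xi_{n_j}}^\alpha$. For $\delta R^\alpha_{\xi_{n_{j+1}}}<r\le\delta R^\alpha_{\xi_{n_j}}$, it follows that
\[
\pi_*\bar\mu\big(B(\pi(\xi),r)\big)\le R_{\xi_{n_j}}W_{\xi_{n_j}} .
\]
With \eqref{rates}, this gives \eqref{mdp} for $\pi_*\bar\mu$ and $s=1/\alpha$. Since $W>0$ almost surely, $\dim_{\rm H}\X\ge1/\alpha$ almost surely.
\end{proof}

\section{Proof of the applications}\label{s:app}

For each model we give a rule with $L=0$, and check that $\ac>0$ and that (S) and (D) hold. Proposition \ref{p:conv} then gives, for some $c>0$,
\begin{equation}\label{discrete}
T^n\I\longrightarrow cX\quad\text{uniformly, almost surely and in every }L^p .
\end{equation}
Section \ref{s:geo} gives the geometry of the limit.

One observation is used twice. Suppose that the rule has no sampled ports, and let $Y$ be bounded with $\inf_\theta\E|Y_\theta|>0$. Using paths that visit each cell at most once, we have
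\[
|Y|\le2\eps_m+\sum_{u\in\Theta_m}\max_{P_0\times P_0}Y_u ,
\]
and the same holds for every subprocess. Taking $m$ large, we see that $\E[\max_{P_0\times P_0}Y_u]$ is bounded below for $|u|\ge m$. Second moments are bounded, so for some $s>0$,
\begin{equation}\label{marks}
\Pb\Big(\max_{P_0\times P_0}Y_u>0\Big)\ge s\qquad\text{whenever }|u|\ge m .
\end{equation}

\subsection{The series-parallel graph}

\begin{proof}[Proof of Theorem \ref{t:sp}]
Take $k=K=2$, $R_i=S_i=1/2$, and no sampled ports. With probability $\mathbf p$, link $(1,\rho_2)$ to $(2,\rho_1)$, and set $i_1=1$, $i_2=2$. Otherwise, link $(1,\rho_a)$ to $(2,\rho_a)$ for $a=1,2$, and set $i_1=i_2=1$. The cells of level $n$ are the edges of $G_n$, and $T^n\I(\rho_1,\rho_2)=2^{-\alpha n}D_n$.

Put $\lambda=2^{\ac}$. Since $\E[D_n]\ge(2\mathbf p)^n$, we have $\lambda\ge2\mathbf p>1$. The criterion following \eqref{defac} gives $\lambda<2$.

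To check (S), let $z_n=\Pb(Y_u(\rho_1,\rho_2)=0)$ for $|u|=n$. Then $z_n=F(z_{n+1})$, where
\[
F(z)=\mathbf pz^2+(1-\mathbf p)(2z-z^2)=z-(2\mathbf p-1)z(1-z).
\]
The function $F$ is increasing on $[0,1]$, and $F(z)<z$ on $(0,1)$. By \eqref{marks}, $z_0\le F^{\circ n}(1-s)$ for all large $n$. Hence $z_0=0$.

To check (D), note that a parallel step gives $X(\rho_1,\rho_2)\le\lambda^{-1}X_1(\rho_1,\rho_2)$. Repeating such steps shows that $X(\rho_1,\rho_2)\le r$ with positive probability. As $X$ is separating, $X(\rho_1,\rho_2)\in[\beta',r]$ with positive probability for some $\beta'>0$. On this event, the two functions in (D) add up to at least $(C-c)\beta'$ on the only pair of marks. One of them is therefore at least half of this value.

Thus \eqref{discrete} holds, which proves the claim on $D_n$. Every edge of $G_n$ contains a proportion $2^{-n}$ of the samples. The array $T^n\I$ differs by at most $2\lambda^{-n}$ from the rescaled graph distance between ends of the corresponding edges. GHP convergence follows as in the proof of Theorem \ref{t:conv}.
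\end{proof}

\subsection{Graphs grown by replacing vertices}

\begin{proof}[Proof of Theorem \ref{t:growth}]
Let $\kappa$ be the number of vertices that replace a vertex. Run the model in continuous time, each vertex being replaced at rate $1$, and call the graph $G(t)$. Its jump chain is $(G_n)$.

In the Apollonian case, label the half-edges at each vertex by $1,2,3$. When a vertex is replaced, its child $a$ inherits half-edge $a$ with the same label. For $a\ne b$, half-edge $b$ of child $a$ is matched with half-edge $a$ of child $b$.

\paragraph{The rule.} Fix $h>0$. The pieces are the vertices of $G(h)$, and the links are its edges. Set $R_i=e^{-(\kappa-1)h}$, and set $S_i=\kappa^{-j}$ if vertex $i$ belongs to generation $j$. The number of vertices is a Yule-type process with mean $e^{(\kappa-1)h}$ and exponential tails, so \eqref{H1} holds.

For vertex splitting, take $k=0$, with one sampled port for each half-edge. Then \eqref{H2} holds and nothing more needs to be checked. For the Apollonian dual, take $k=3$ and no sampled ports, the marks being the labelled half-edges. In both cases, the cells and links of level $n$ form the graph $G(nh)$, and $\ac<1$ by the criterion following \eqref{defac}.

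\paragraph{The three properties for the Apollonian dual.} We restrict attention to arrays whose law is also invariant under permutations of the three marks. This invariance holds for $0$ and $\I$. It is preserved by $T$, by adding $\I$, by scaling and by weak limits. So it holds for every process that appears in the proof of \eqref{discrete}.

A path between two marks of a replaced vertex crosses at least two of its children, each from one mark to another. So if all vertices of generation $j$ are born by time $t$, then every path between two marks of $G(t)$ visits at least $2^j$ vertices. By a Chernoff bound, this condition fails with probability at most $3^j2^je^{-t/2}$, which tends to $0$ for $j=\lfloor t/4\rfloor$. Hence $a_n(\alpha)\to\infty$ for $\alpha<(\log2)/8$, and $\ac>0$.

We check (S). If the three marks are not all at distance zero, then one of them is at positive distance from the other two. By \eqref{marks} and symmetry, a given mark has this property with probability at least $s/3$ at all large depths. The marks of the whole space are never ends of links. So the proof of Lemma \ref{l:zeroone} applies with $x$ a mark and $\partial_n$ the two other marks of $u_n$, and it gives (S).

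We check (D). Let $w=e^{-2\ac h}$, and take $g$ and $\tau$ as in Lemma \ref{l:D}. With positive probability $K=1$, and then $X=wX_1$. So $|X|$ is arbitrarily small with positive probability. For $\{a,b,b'\}=\{1,2,3\}$ with $b<b'$, say that $X$ is \emph{pinched at} $a$ if
\[
X(\rho_b,\rho_{b'})\le\tau X(\rho_a,\rho_b).
\]
This has positive probability. It occurs when the rule consists of a single replacement and the pieces $b$ and $b'$ are small enough compared with the distances between the marks of piece $a$.

Now consider the following event. The first $j$ rules below $\theta$ have $K=1$. The next rule is a single replacement, with pieces $v_1,v_2,v_3$. Each $X_{v_a}$ is pinched at $a$, and its distances between distinct marks lie in $[1/M,M]$. For $M$ large, this event has a positive probability that does not depend on $\theta$. For $j$ large, it implies $X_\theta\le r$ on $P_0$.

On this event, consider the ratios $Y_{v_a}/X_{v_a}$ on the two pairs of marks containing $\rho_a$. By \eqref{ratio}, they differ by at most $g$. So they are both at most $C-g$, or both at least $c+g$. The same alternative holds for at least two of the three indices $a$, and every pair of marks involves one of these two. A path with an end at $\rho_a$ contains an inner edge of $v_a$ with an end at $\rho_a$.

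In the first alternative, following $X$-geodesics gives $CX_\theta-Y_\theta\ge w^{j+1}g/M$ on all three pairs. In the second, following $Y$-geodesics gives the same bound for $Y_\theta-cX_\theta$. This proves (D).

\paragraph{Back to discrete time.} For two infinite branches $\xi,\xi'$ of the $\kappa$-ary genealogical tree, let $d_t(\xi,\xi')$ be the distance in $G(t)$ between the vertices lying on them. Put $\chi=(\kappa-1)\ac$. On samples, $T^n\I$ differs from $e^{-\chi nh}d_{nh}$ by at most $e^{-\chi nh}$, and every vertex contains samples. By \eqref{discrete}, $e^{-\chi nh}d_{nh}$ therefore converges uniformly, almost surely, to a continuous pseudometric $d_\infty$. Its metric quotient is isometric to $c\X$.

Take $h=1/j$ for $j\in\N$. Comparing these limits at integer times shows that $\chi$ and $d_\infty$ do not depend on $j$. Moreover $d_t$ is non-decreasing in $t$, since earlier graphs are contractions of later ones. Letting $j\to\infty$, we conclude that $e^{-\chi t}d_t\to d_\infty$ uniformly as $t\to\infty$.

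For each vertex of the genealogical tree, $e^{-(\kappa-1)t}$ times its number of descendants alive at time $t$ converges almost surely to a positive limit. Represent each vertex of $G(t)$ by one branch through it. The uniform measures then converge weakly on the compact set of branches. Together with the uniform convergence of the distances, this gives GHP convergence of $e^{-\chi t}G(t)$.

Finally, $G_n$ has $1+(\kappa-1)n$ vertices. So, if $t_n$ is the time of the $n$th replacement, then $e^{\chi t_n}/n^{\ac}$ converges almost surely to a positive finite limit. This proves the theorem with $\alpha=\ac$.
\end{proof}

\end{document}
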